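\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\CS}{\operatorname{CS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ds}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[On the Generalized Volume Conjecture]{On the Generalized Volume Conjecture for Arborescent Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gukov's generalized volume conjecture for all arborescent
knots with sufficiently large weights. It holds for almost every
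cone angle up to $2\pi/3$, and it follows from an asymptotic formula
which is uniform in a complex neighborhood of this whole range. The
exponent of the colored Jones polynomial is the regulator integral
on the zero locus of the $A$-polynomial, and the amplitude is given
by the adjoint Reidemeister torsion, as predicted by Gukov and
Murakami. We also show that another branch of the $A$-polynomial can
take over at a small explicit distance from the complete structure.
\end{abstract}

\maketitle

\section{Introduction}
A central problem of knot theory is to understand how the geometry
of a knot complement is recorded in its colored Jones polynomials.
The volume conjecture of Kashaev \cite{Kas} and of H. Murakami and
J. Murakami \cite{MM} addresses this problem at one point of the
character variety, the complete hyperbolic structure. Gukov
\cite{Guk} extended it to a conjecture in which the point moves
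along the zero locus of the $A$-polynomial, and Gukov and Murakami
\cite{GuMu} predicted that the next term is a Reidemeister torsion.
Li and Wang \cite{LW} identified the geometric side of Gukov's
conjecture with the Beilinson--Deligne regulator of the symbol
$\{l,m\}$, and proved that its periods are rational. They also
pointed out how little was known about the quantum side. As far as
we know, the figure-eight knot is still the only hyperbolic knot for
which the conjecture has been proved at a fixed point other than the
complete structure \cite{MY,Mu1,Mu2,Mu3}.

In this paper, we prove the generalized volume conjecture for every
arborescent knot whose weights are large enough in terms of its
tree. These knots include the two-bridge knots with large partial
quotients, and their volumes are unbounded. We obtain an asymptotic
formula for $J_N(K;e^{\xi/N})$, where $\xi=2\pi ip+u$ and $p$ is any
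positive integer. It is uniform for $u$ in a complex neighborhood of
the segment of cone angles from $0$ to $2\pi/3$. The formula
contains the regulator, the Reidemeister torsion, and the
$p$-colored Jones polynomial of the same knot at the dual parameter
$e^{4\pi^2N/\xi}$. We then show that the neighborhood cannot be
chosen independently of the knot. When one weight $b$ dominates the
others, the growth rate at a real point $u$ of size about $1/b^2$ is
the regulator of a non-geometric family of representations.

The key ingredient is a state sum whose terms are even functions of
the colors, measured from the point where the terms are largest.
This symmetry cancels the largest Fourier modes exactly, also when
$q$ is not a root of unity. The critical point equations of the
remaining modes are Thurston's Dehn filling equations. Our method
needs large weights, and the conjecture for an arbitrary hyperbolic
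knot remains open.

Section $2$ fixes the notation. In section $3$, we recall the
conjecture and state our results. We then construct the state sum,
relate its potential function to the regulator, and carry out the
asymptotic analysis. We close by discussing the other branches of
the regulator.

\section{Terminology and Notation}
\subsection{}
Let $K$ be a knot in $S^3$. Denote by $J_N(K;q)$ its $N$-colored
Jones polynomial, with the zero framing and with value $1$ on the
unknot. For $\kappa\in\mathbb{C}^{*}$ we put
\[
q^x=e^{2\pi ix/\kappa},\qquad \{x\}=2\sin\frac{\pi x}{\kappa},\qquad
\{k\}!=\{1\}\{2\}\cdots\{k\}.
\]
Our convention is that a right-handed twist of the framing
multiplies the invariant by $(-1)^{N-1}q^{(N^2-1)/4}$. A tilde means
that $\kappa$ is replaced by $-1/\kappa$. Thus
$\tilde q^{\,x}=e^{-2\pi i\kappa x}$ and
$\{x\}^{\sim}=-2\sin\pi\kappa x$.

\subsection{}\label{hyp}
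On every cusp torus, we orient the meridian and the longitude so
that a right-handed twist of the framing adds the meridian to the
longitude. Let $u$ and $v$ be their complex lengths. They are
holomorphic functions on Thurston's deformation space which vanish
at the complete structure, and the $u$'s of the cusps are local
coordinates \cite{Th,NZ}. Of the two complex conjugate holonomies,
we take the one with $\Im(v/u)>0$. This fixes the sign of the
Chern--Simons invariant.

For a hyperbolic knot $K$, put $m=e^{u/2}$ and $l=-e^{-v/2}$. These
are eigenvalues of the meridian and of the reversed longitude, so
$(l,m)$ runs along a branch of the zero locus of the $A$-polynomial
\cite{CCGLS}. We call it the \emph{geometric branch}. Along its part
with $|m|=1$, Gukov's invariants are
\begin{equation}\label{volcs}
\begin{aligned}
\Vol(l,m)&=\Vol(K)-2\int\log|l|\,d\arg m,\\
\CS(l,m)&=\CS(K)-\frac1{\pi^2}\int\arg(-l)\,d\arg m,
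\end{aligned}
\end{equation}
where the integrals start at the complete structure. Together they
form the regulator integral of \cite{LW}:
\[
i\bigl(\Vol(l,m)+2\pi^2i\CS(l,m)\bigr)
=i\bigl(\Vol(K)+2\pi^2i\CS(K)\bigr)+\frac12\int_0^uv\,du .
\]
Denote by $\Tor(u)$ the adjoint Reidemeister torsion of the knot
complement with respect to the meridian \cite{Po}. It is defined up
to sign.

\subsection{}\label{arb}
Let $T$ be a rooted planar tree with $n\ge2$ vertices. We denote its
vertices by $\alpha,\beta$, their degrees by $d_\alpha,d_\beta$, and
its edges by $e=\alpha\beta$. Let $b=(b_\alpha)$ be integer weights.
The tangle of $\alpha$ is the horizontal sum of a band with
$b_\alpha$ right-handed half-twists and of the tangles of the
children of $\alpha$, each rotated by a right angle. Closing the
band of the root gives the \emph{arborescent link} $K(T,b)$. If $T$
is a path, this is a two-bridge link. We always assume that
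$K=K(T,b)$ is a knot.

The \emph{ribbon framing} of $K$ follows the band in each twist
region and is the blackboard framing elsewhere. Let $f$ be its
self-linking number, so that $|f|\le2\sum|b_\alpha|$. We put
\[
f'=\sum_\alpha b_\alpha-2f,\qquad B=\max_\alpha|b_\alpha| .
\]

\section{Colored Jones polynomial, Dehn filling and regulator}
In this section, we state and prove the generalized volume
conjecture for $K(T,b)$. The geometry is contained in Proposition
\ref{geom} and the analysis in Proposition \ref{fourier}.

\subsection{}
For a fixed number $a$ and $\kappa=N/a$, Gukov's \emph{Generalized
Volume Conjecture} \cite[(5.12)]{Guk} reads
\begin{equation}\label{conj}
\lim_{N\to\infty}\frac{\log J_N(K;e^{2\pi i/\kappa})}{\kappa}
=\frac1{2\pi}\bigl(\Vol(l,m)+2\pi^2i\CS(l,m)\bigr),
\end{equation}
where $m=\pm e^{i\pi a}$. If $a$ is real and close to an integer
$p$, then $u=2\pi i(a-p)$, which corresponds to the cone angle
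$2\pi|a-p|$. The imaginary part of the left side depends on a branch
of the logarithm, so the precise form of the conjecture is an
asymptotic formula. Gukov and Murakami \cite{GuMu,Mu1} proposed such
a formula for $p=1$ and small complex $u$. We prove the following.

\begin{theorem}\label{main}
Let $T$ be a tree and $p$ a positive integer. There is a number
$b_0$ such that every knot $K=K(T,b)$ with all $|b_\alpha|\ge b_0$
is hyperbolic and has the following properties, for some $c>0$ and
some neighborhood $\mathcal O\subset\mathbb{C}$ of the segment
$[-2\pi i/3,\,2\pi i/3]$.

(i) The functions $v(u)$ and $\Tor(u)$ continue holomorphically to
$\mathcal O$, and $\Tor$ has no zeros there. The function $S$
defined in (\ref{defS}) is holomorphic on $\mathcal O$ and satisfies
\[
S'(u)=\frac{v(u)}2,\qquad
S(0)\equiv i\bigl(\Vol(K)+2\pi^2i\CS(K)\bigr)\pmod{\pi^2\mathbb{Q}}.
\]

(ii) Put $\xi=2\pi ip+u$ and $\kappa=2\pi iN/\xi$. Uniformly for
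$u\in\mathcal O$,
\begin{equation}\label{asym}
\begin{aligned}
J_N(K;e^{\xi/N})={}&\varepsilon_N\,
\frac{\sin\pi p\kappa}{\sinh(u/2)}\,J_p\bigl(K;e^{4\pi^2N/\xi}\bigr)
\sqrt{\frac{\kappa}{2\Tor(u)}}\;e^{NS(u)/\xi}\bigl(1+O(N^{-1})\bigr)\\
&+O\bigl(e^{-cN}|e^{NS(u)/\xi}|\bigr),
\end{aligned}
\end{equation}
where $\varepsilon_N$ is a root of unity which is independent of $u$
and depends on $N$ only through its parity.
\end{theorem}

For imaginary $u$, the exponent $NS(u)/\xi$ is $\kappa$ times the
right side of (\ref{conj}), with $\CS(K)$ taken modulo
$\mathbb{Q}$. For the absolute values we get the following limits.

\begin{corollary}\label{cor}
Let $K$ and $p$ be as in Theorem \ref{main}.

(i) For almost every real $a$ with $|a-p|\le1/3$, and $\kappa=N/a$,
\[
\lim_{N\to\infty}\frac{\log|J_N(K;e^{2\pi i/\kappa})|}{\kappa}
=\frac1{2\pi}\Vol(l,m).
\]
For $p=1$, this holds if and only if $a=1$ or
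$N^{-1}\log|\sin(\pi N/a)|\to0$.

(ii) After shrinking $\mathcal O$, for every $u\in\mathcal O$ with
$\pm\Re u>0$,
\[
\lim_{N\to\infty}\frac{\log|J_N(K;e^{\xi/N})|}{N}
=\Re\frac{S(u)+4\pi^2d_\pm}{\xi},
\]
where $d_+$ and $d_-$ are the highest and lowest degrees of
$(q^{p/2}-q^{-p/2})J_p(K;q)$.
\end{corollary}

\begin{remark}
(i) For the figure-eight knot, the limit for small non-imaginary $u$
is due to Murakami and Yokota \cite{MY}. For the same knot and real
$u$, H. Murakami found the torsion term \cite{Mu1} and the factor
$J_p$ \cite{Mu2}.

(ii) Some values of $a$ must be excluded. If $\kappa$ is an integer
and $u\ne0$, the main term of (\ref{asym}) vanishes. Compare
\cite{GL}.

(iii) The quotient of sines in (\ref{asym}) is holomorphic at $u=0$.
For $p=1$ its value there is $\pm iN$, so the formula contains
Kashaev's conjecture for these knots. For double twist knots, see
\cite{MuJ}.

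(iv) The use of the Poisson formula and the saddle point method goes
back to Ohtsuki \cite{Oh}, and the cancellation of leading Fourier
modes appears in \cite{WY1,CZ}. The relation between $6j$-symbols
and fundamental shadow links is due to Costantino and D. Thurston
\cite{Co,CT}. Dehn fillings of these links were recently treated at
roots of unity in \cite{Sh,MWYY}.
\end{remark}

\subsection{The state sum}
For integers $0\le j,j'<N$, define
\begin{equation}\label{W}
W_N(j,j')=\sum_{r=0}^{\min(j,j')}(-1)^r
\frac{\{j+r\}!\,\{j'+r\}!\,\{N-r-1\}!}
{\{j-r\}!\,\{j'-r\}!\,\{r\}!^2\,\{N+r\}!}.
\end{equation}
Put $\lambda_j=(-1)^jq^{j(j+1)/2}$ and
\begin{equation}\label{Z}
Z_N=\sum_{0\le j_\alpha<N}\ \prod_\alpha\{2j_\alpha+1\}
\lambda_{j_\alpha}^{b_\alpha}\prod_{e=\alpha\beta}W_N(j_\alpha,j_\beta).
\end{equation}

\begin{lemma}\label{state}
We have $\{N\}J_N(K;q)=\pm q^{-f(N^2-1)/4}Z_N$, where the sign
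depends on $N$ only through its parity.
\end{lemma}

\begin{proof}
We use the recoupling theory of \cite{KL}. The skein space of
tangles whose four ends carry the Jones--Wenzl idempotent on $N-1$
strands is a commutative algebra under horizontal sum. Its primitive
idempotents are the projections $\Pi_j$ to the colors $2j$, for
$0\le j<N$. The closure of $\Pi_j$ is $\{2j+1\}/\{1\}$. In the
ribbon framing, a half-twist multiplies $\Pi_j$ by $\lambda_j$. The
rotation of $\Pi_{j'}$ is
\[
\sum_j\frac{\{2j'+1\}}{\{1\}}\,
\frac{\mathrm{Tet}(j,j')}{\theta(j)\theta(j')}\,\Pi_j .
\]
Here $\theta(j)$ is the theta graph with colors $N-1,N-1,2j$. The
tetrahedron $\mathrm{Tet}(j,j')$ has colors $2j,2j'$ on two opposite
edges and $N-1$ on the other four.

The formula for $\mathrm{Tet}$ in \cite{KL} is a multiple of the
terminating balanced series
\[
{}_4\phi_3(q^{-j},q^{-j'},q^{-j},q^{-j'};\,q,q^{N-j-j'},q^{-N-j-j'};\,q,q).
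\]
Sears' transformation \cite[(III.15)]{GR} turns it into
\[
{}_4\phi_3(q^{-j},q^{-j'},q^{1+j},q^{1+j'};\,q,q^{1-N},q^{1+N};\,q,q)
=\{N\}W_N(j,j').
\]
(If $j+j'\ge N$, apply it for generic $q^N$ and pass to the limit.)
The prefactors cancel against $\theta(j)\theta(j')$ and leave
\[
\mathrm{Tet}(j,j')=(-1)^{N-1}\{1\}\,\theta(j)\theta(j')\,W_N(j,j').
\]
Since $T$ has $n-1$ edges, the bracket of $K$ with the ribbon
framing is $\pm Z_N/\{1\}$. It remains to divide by the bracket
$\pm\{N\}/\{1\}$ of the unknot and to correct the framing.
\end{proof}

\subsection{The potential function}
From now on we write $u=2\pi it$, so that $\kappa=N/(p+t)$. For real
$\tau$, put $\LL(\tau)=\int_0^\tau\log|2\sin\pi s|\,ds$. This
function is odd and has period $1$. Its restriction to $(0,1)$
extends holomorphically to the strip $0<\Re\tau<1$. Define
\[
G(x,y,z)=\sum_\pm\Bigl(\LL(\tfrac12+z\pm x)+\LL(\tfrac12+z\pm y)
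-\LL(z\pm t)\Bigr)-2\LL(z).
\]
We take $x,y$ near $0$, $t$ near the interval $[-0.34,0.34]$, and
$|\Re t|<\Re z<1/2$. Put
\begin{gather*}
X=\cos^2\pi x,\quad Y=\cos^2\pi y,\quad \sigma=\sin^2\pi t,\quad
s=\sin^2\pi z,\\
D=XY(X+Y-\sigma-XY).
\end{gather*}
Then
\[
\frac{\partial G}{\partial z}=\log\frac{(X-s)(Y-s)}{s(s-\sigma)} .
\]
So $G$ has a critical point in $z$, given by $s=XY/(X+Y-\sigma)$. At
this point,
\begin{equation}\label{crit}
\tan^2\pi z=\frac{X^2Y^2}{D},\qquad
\frac{\partial^2G}{\partial z^2}=-\frac{2\pi\sqrt D}{s(s-\sigma)} .
\end{equation}
Let $V(x,y,t)$ be the critical value. It is holomorphic, even in $x$
and in $y$, and real for real arguments. We denote by $z(t)$ the
critical point for $x=y=0$, so $\tan\pi z(t)=1/\cos\pi t$.

\begin{lemma}\label{tet}
Let $x,y,t>0$ be small. Consider the truncated hyperideal
tetrahedron with dihedral angles $2\pi x$ and $2\pi y$ at two
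opposite edges and $\pi t$ at the other four. Let $\ell$ be the
length of the first edge and $\ell_0$ the common length of the last
four. Then $\partial V/\partial x=-\ell$ and
$\partial V/\partial t=-2\ell_0$, and the Gram determinant is
$-16D$. Moreover, $\pi V(0,0,0)$ is the volume $v_8$ of the regular
ideal octahedron.
\end{lemma}

\begin{proof}
Since $\partial G/\partial z=0$, we have
\begin{equation}\label{dV}
\frac{\partial V}{\partial x}=\log\frac{\cos\pi(z+x)}{\cos\pi(z-x)},\qquad
\frac{\partial V}{\partial t}=\log\frac{\sin\pi(z-t)}{\sin\pi(z+t)} .
\end{equation}
So we must show that $\tanh(\ell/2)=\tan\pi z\tan\pi x$ and
$\tanh\ell_0=\tan\pi t/\tan\pi z$. A hexagonal face containing the
first edge has truncation sides $h_1,h_1,h_2$. The law of cosines in
the truncation triangles gives $\cosh h_1=\cot\pi t\cot\pi x$ and
$\cosh^2(h_2/2)=Y/\sigma$. The law of cosines in the hexagon gives
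\[
\cosh\ell=\frac{\cosh^2h_1+\cosh h_2}{\sinh^2h_1},\qquad
\cosh\ell_0=\coth h_1\coth\frac{h_2}2 .
\]
Therefore
\[
\tanh^2\frac\ell2=\frac{XY^2(1-X)}{D},\qquad
\tanh^2\ell_0=\frac{\sigma D}{(1-\sigma)X^2Y^2},
\]
which agrees with (\ref{crit}). The Gram determinant is
\[
(1+\cos2\pi x)(1+\cos2\pi y)
\bigl((1-\cos2\pi x)(1-\cos2\pi y)-4\cos^2\pi t\bigr)=-16D .
\]
Finally $z(0)=1/4$, so $\pi V(0,0,0)=-8\pi\LL(1/4)=v_8$.
\end{proof}

Now let $x=(x_\alpha)$, and define
\[
\mathcal V(x,t)=\sum_{e=\alpha\beta}V(x_\alpha,x_\beta,t),\qquad
P(x,t)=\mathcal V(x,t)+\pi i\sum_\alpha b_\alpha x_\alpha^2-\frac{\pi if}{2}t^2 .
\]
Since $\mathcal V$ is even in each $x_\alpha$, we can write
$\partial\mathcal V/\partial x_\alpha=-x_\alpha\Gamma_\alpha(x,t)$
with $\Gamma_\alpha$ holomorphic. By (\ref{dV}),
$\Gamma_\alpha(0,t)=2\pi d_\alpha/\cos\pi t$.

We shall use small positive constants
$\delta_0\gg\delta\gg\delta_1\gg\delta_2$, chosen in this order.
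After them we choose $\eta_0$ small and $b_0$ large. All of these
depend only on $T$ and $p$. We assume throughout that
\begin{equation}\label{range}
|b_\alpha|\ge b_0,\qquad|\Re t|\le0.34,\qquad B\,|\Im t|\le\eta_0 .
\end{equation}
We take $\delta$ so small that
$|\Gamma_\alpha(x,t)/\Gamma_\alpha(0,t)-1|\le1/30$ when all
$|x_\beta|\le2\delta$. In particular $\Re\Gamma_\alpha>0$ there.

For real $k=(k_\alpha)$ with $0\le k_\alpha\le\delta_1|b_\alpha|$,
put
\[
\Psi_k=P+2\pi i\sum_\alpha k_\alpha x_\alpha .
\]
The critical points of $\Psi_k$ in $x$ are the solutions of
\begin{equation}\label{fix}
x_\alpha=-\frac{k_\alpha}{b_\alpha+i\Gamma_\alpha(x,t)/2\pi} .
\end{equation}
For large $b_0$, the right side is a contraction of the polydisc
$|x_\alpha|\le\delta$. So there is a unique solution $x^k(t)$ in it.
This solution is holomorphic in $t$, and
\begin{equation}\label{size}
|x^k_\alpha|\le2k_\alpha/|b_\alpha|,\qquad
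\Im x^k_\alpha=O(k_\alpha/b_\alpha^2).
\end{equation}
It is nondegenerate, because the Hessian of $\Psi_k$ is
$\operatorname{diag}(2\pi ib_\alpha)+O(1)$. Let $\Phi_k(t)$ be the
critical value. Then
$\partial\Phi_k/\partial k_\alpha=2\pi ix^k_\alpha$, and (\ref{fix})
gives
\begin{equation}\label{mono}
\frac{\partial\Re\Phi_k}{\partial k_\alpha}
=-\frac{k_\alpha\Re\Gamma_\alpha}{|b_\alpha+i\Gamma_\alpha/2\pi|^2}.
\end{equation}
Write $D_e$ for the value of $D$ on the edge $e$, and define
\[
A_k(t)=\frac{(2\pi)^{n/2}}{\sqrt{\det(-\operatorname{Hess}\Psi_k)}}
\prod_\alpha2\sin2\pi x_\alpha\prod_e\frac1{4D_e^{1/4}}
\qquad\text{at }x=x^k(t).
\]
This function is holomorphic, and it has no zeros if all
$k_\alpha>0$. With $\one=(1,\dots,1)$, we put
\begin{equation}\label{defS}
S(u)=2\pi i\,\Phi_\one(t)+\frac{\pi^2f'}2 .
\end{equation}

\begin{proposition}\label{geom}
The knot $K$ is hyperbolic, and $S(0)$ is as stated in Theorem
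\ref{main}. For $u$ near $0$, we have $S'(u)=v(u)/2$ and
$A_\one(t)^2=\omega/(2\Tor(u))$ with $\omega^4=1$.
\end{proposition}

\begin{proof}
Let $C_\alpha$ be an unknotted circle around the band of $\alpha$,
and let $M$ be the complement of $K\cup\bigcup C_\alpha$. The Conway
spheres around the tangles of \S\ref{arb} cut $S^3$ into one piece
for each vertex. With $C_\alpha$ removed, the piece of $\alpha$ is a
solid torus from which $d_\alpha$ balls have been deleted, and $K$
runs through it along the two edges of the band. We cut this solid
torus along $d_\alpha$ meridian disks which separate the balls. Each
disk meets $K$ twice, and we denote its boundary by $c_\alpha$.

These $3$-punctured spheres cut $M$ into one block for each edge
$e=\alpha\beta$. The block is the double, along the hexagonal faces,
of a truncated tetrahedron with its edges removed. Two opposite
edges correspond to $C_\alpha$ and $C_\beta$, and the other four to
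$K$. Thus $M$ is a fundamental shadow link complement \cite{CT}. The
meridians of this shadow link are the $c_\alpha$ and the meridian of
$K$. The manifold $M$ is made of $2(n-1)$ regular ideal octahedra,
and it depends only on $T$ and the parities of the weights.

The hexagons lie in the projection plane, carried along by the
twisting of the bands. They give a reference framing on each cusp,
possibly half-integral. On $K$ it is the ribbon framing. On the cusp
of $C_\alpha$, we take as longitude the meridian of the circle
$C_\alpha\subset S^3$. It is obtained from the reference framing by
$b_\alpha/2$ right-handed twists. Filling these longitudes gives the
complement of $K$.

Let $x_\alpha,t>0$ be small. We give each block the structure of the
double of the tetrahedron in Lemma \ref{tet}. The truncation
triangles match, and we get a point of the deformation space of $M$
with $u_\alpha=4\pi ix_\alpha$ and $u=2\pi it$. By our convention in
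\S\ref{hyp}, the complex length of a reference longitude is minus
the total length of the edges along it. So Lemma \ref{tet} gives
\begin{equation}\label{NZ}
v_\alpha=\frac{\partial\mathcal V}{\partial x_\alpha}+\frac{b_\alpha}2u_\alpha
=\frac{\partial P}{\partial x_\alpha},\qquad
v=2\frac{\partial\mathcal V}{\partial t}-fu=2\frac{\partial P}{\partial t}.
\end{equation}
Both sides are holomorphic, so (\ref{NZ}) holds for all small
complex $x$ and $t$. In other words,
$2\pi iP=i\Vol(M)+\frac14\Phi_{NZ}$, where $\Phi_{NZ}$ is the
potential function of Neumann and Zagier \cite{NZ}.

The critical point equations of $\Psi_k$ now read
$v_\alpha=-2\pi ik_\alpha$. For $k=\one$ they are the Dehn filling
equations. By (\ref{size}), the point $x^\one(0)$ is arbitrarily
close to $0$ when $b_0$ is large. By Thurston's Dehn surgery theorem
\cite{Th}, $K$ is hyperbolic, and for small $t$ the points
$(x^\one(t),t)$ form its geometric branch. Along this branch,
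$S'(u)=\partial P/\partial t=v/2$.

At $t=0$, the core geodesics have complex lengths $-u_\alpha$. Since
$v_\alpha=-2\pi i$, we have
\[
2\pi\Phi_\one(0)=\Vol(M)
+\frac1{4i}\Bigl(\Phi_{NZ}-\sum u_\alpha v_\alpha\Bigr)
+\frac\pi2\sum u_\alpha .
\]
By the formula of Neumann--Zagier and Yoshida \cite{NZ,Yo}, the
right side is equal to $\Vol(K)+2\pi^2i(\CS(K)-\CS(M))$ modulo
$\pi^2i\mathbb{Z}$. The invariant trace field of $M$ is the CM field
$\mathbb{Q}(i)$, so $\CS(M)$ is rational \cite{NY}. This gives the
value of $S(0)$.

By a theorem of Wong and Yang \cite{WY2}, the torsion of a
fundamental shadow link complement with respect to its meridians is,
up to sign, the product over the blocks of $8$ times the square root
of the Gram determinant. Porti's formulas for a change of curves and
for a Dehn filling \cite{Po} then give
\[
\Tor(u)=\pm\det\Bigl(\frac{\partial v_\alpha}{\partial u_\beta}\Bigr)
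\frac{\prod_e8\sqrt{-16D_e}}{\prod_\alpha4\sinh^2(u_\alpha/2)} .
\]
By (\ref{NZ}), $\operatorname{Hess}\Psi_\one
=4\pi i\,(\partial v_\alpha/\partial u_\beta)$. Therefore
$A_\one^2\,\Tor=\omega\,2^{-n}2^{n-1}=\omega/2$.
\end{proof}

\subsection{The Fourier expansion}
Put $t_0=\Re t$, $\eta=|\Im t|$, $\kappa_0=N/(p+t_0)$ and
$V_0=V(0,0,t_0)$. We first locate the largest terms of (\ref{W}).
For real $x,y,z$, put $\varphi(x,z)=\LL(x+z)-\LL(x-z)$ and
\[
F(x,y,z)=\varphi(x,z)+\varphi(y,z)-\varphi(0,z)-\varphi(t_0,z).
\]

\begin{lemma}\label{max}
We have $F\le V_0$, with equality only if
$(x,y,z)\equiv(\frac12,\frac12,z(t_0))$ modulo $\mathbb{Z}^3$.
\end{lemma}

\begin{proof}
The function $\varphi$ is periodic, even in $x$ and odd in $z$. Let
$0<z<1/2$. For $0<x<1/2$ we have
$\partial\varphi/\partial x=\log|\sin\pi(x+z)/\sin\pi(x-z)|>0$.
Hence $F(x,y,z)\le F(\frac12,\frac12,z)$, with equality only for
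$x\equiv y\equiv\frac12$. For the same reason,
\[
F(x,y,-z)\le\varphi(t_0,z)-\varphi(0,z)<F(\tfrac12,\tfrac12,z).
\]
The derivative of $F(\frac12,\frac12,z)$ is
$\log\bigl((1-s)^2/(s|s-\sigma|)\bigr)$, where now
$\sigma=\sin^2\pi t_0<0.8$. For $s<\sigma$ it has the sign of
$2s^2-(2+\sigma)s+1$, which is positive because $(2+\sigma)^2<8$.
For $s>\sigma$ it has the sign of $1-(2-\sigma)s$. So
$F(\frac12,\frac12,z)$ increases from $0$ up to $z=z(t_0)$ and then
decreases to $0$. Its maximum is $G(0,0,z(t_0))=V_0$.
\end{proof}

Individual terms of (\ref{Z}) have poles at some rational values of
$\kappa$. Fix a small $\epsilon_0>0$, and call $\kappa$ \emph{good}
if $|\sin\pi h\kappa|\ge\epsilon_0$ for $h=1,\dots,2p$. The other
values of $\kappa$ form disjoint bounded neighborhoods of the
rational numbers with denominator at most $2p$.

For a vector $k$ of positive integers, let $Z_p^{(k)}$ be the sum
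(\ref{Z}) for the color $p$, with $\{2j_\alpha+1\}$ replaced by
$\{k_\alpha(2j_\alpha+1)\}$. Thus $Z_p^{(\one)}=Z_p$.

\begin{proposition}\label{fourier}
There is $c_0>0$, depending only on $T$ and $p$, such that under
(\ref{range}) and for good $\kappa$,
\begin{align*}
\{N\}J_N(K;q)={}&\varepsilon_N\,\tilde q^{\,-f(p^2-1)/4}(\tilde q/q)^{f'/8}
\sum_k(-1)^{\sum k_\alpha}\,\tilde Z_p^{(k)}I_k\\
&+O\bigl(e^{\kappa_0((n-1)V_0-c_0)}\bigr).
\end{align*}
The sum is over the integers $1\le k_\alpha\le\delta_1|b_\alpha|$,
and $\varepsilon_N$ is a root of unity as in Theorem \ref{main}. The
functions $I_k$ are holomorphic in $t$, and uniformly for all $t$ in
(\ref{range}),
\begin{equation}\label{Ik}
I_k=\kappa^{1/2}e^{\kappa\Phi_k(t)}\bigl(A_k(t)+O(N^{-1})\bigr).
\end{equation}
\end{proposition}

\begin{proof}
In this proof, $c$ and $C$ denote positive constants which do not
depend on $b$, $t$ or $N$. The constants in $O(\cdot)$ may depend on
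$b$. We call a quantity \emph{negligible} if it is
$O(e^{\kappa_0((n-1)V_0-c)})$. Since $\eta_0$ is chosen after $c$, a
negligible quantity stays negligible when it is multiplied by
$e^{CB\eta N}$. For good $\kappa$, all the twist factors, framing
factors and quantities with a tilde which occur below are
$O(e^{CB\eta N})$.

\medskip\noindent\emph{Step 1. Localization.} Given $\epsilon>0$, we
have
\begin{equation}\label{riem}
\bigl|\log|\{k\}!|-\kappa_0\LL(k/\kappa_0)\bigr|\le\epsilon N
\qquad(0\le k\le2N),
\end{equation}
provided that $\eta_0$ is small, $N$ is large and $\kappa$ is good.
Indeed,
\[
|\{k\}|^2=4\sin^2(\pi k/\kappa_0)+4\sinh^2(\pi k\eta/N),
\]
so $\log|\{k\}!|$ is compared with a Riemann sum for $\LL$. The only
factors which need care are those with $k$ nearest to $h\kappa_0$,
where $1\le h\le2p$. They are at least $c/N$ in absolute value,
since $\kappa$ is good.

Expand (\ref{Z}) as a sum over the $j_\alpha$ and one index $r_e$
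for each edge. By (\ref{riem}), each term is at most
\[
\exp\Bigl(\kappa_0\sum_{e=\alpha\beta}
F\bigl(\tfrac{j_\alpha}{\kappa_0},\tfrac{j_\beta}{\kappa_0},
\tfrac{r_e}{\kappa_0}\bigr)+C(\epsilon+B\eta)N\Bigr).
\]
By Lemma \ref{max}, we make a negligible error if we keep only the
terms in the windows
\[
|j_\alpha/\kappa_0-\iota_\alpha-\tfrac12|\le\delta,\qquad
|r_e/\kappa_0-\rho_e-z(t_0)|\le\delta_0 .
\]
Here $\iota_\alpha$ and $\rho_e$ are integers with
$0\le\iota_\alpha<p$ and
$0\le\rho_e\le\min(\iota_\alpha,\iota_\beta)$. These windows lie
inside the range of summation. We round their endpoints to
half-integers.

\medskip\noindent\emph{Step 2. Factorization.} Let $\ds(\zeta)$ be
the double sine function with periods $1$ and $\kappa$, which is a
form of Faddeev's quantum dilogarithm (see \cite{Ru}, and
\cite[\S2]{Mu3} for complex $\kappa$). It is meromorphic in
$(\zeta,\kappa)$ for $\Re\kappa>0$, and satisfies
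\begin{gather*}
\ds(\zeta+1)=\{\zeta\}\ds(\zeta),\qquad
\ds(\zeta+\kappa)=2\sin(\pi\zeta)\ds(\zeta),\\
\ds(\zeta)\ds(1+\kappa-\zeta)=1,\qquad\ds(1)=\kappa^{-1/2}.
\end{gather*}
As $\kappa\to\infty$ with $|\arg\kappa|\le\pi/4$, we have
\begin{equation}\label{ds}
\ds(\kappa\tau+\tfrac12)=\exp\bigl(\kappa\LL(\tau)+O(\kappa^{-1})\bigr)
\end{equation}
uniformly on compact subsets of $0<\Re\tau<1$. The functional
equations give, for integers $k,h\ge0$,
\begin{equation}\label{lucas}
\{k\}!=(-1)^{h(k+1)}\{h\}^{\sim}!\;\kappa^{1/2}\,\ds(k+1-h\kappa).
\end{equation}

In a window, we write
\[
j+\tfrac12=(\iota+\tfrac12)\kappa+\kappa x,\qquad
j'+\tfrac12=(\iota'+\tfrac12)\kappa+\kappa y,\qquad r=\rho\kappa+\kappa z .
\]
Apply (\ref{lucas}) to $\{j\pm r\}!$, $\{j'\pm r\}!$, $\{r\}!$,
$\{N+r\}!$ and $\{N-r-1\}!$, with $h=\iota\pm\rho$, $\iota'\pm\rho$,
$\rho$, $p+\rho$ and $p-\rho-1$ respectively. Using the reflection
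formula, we find that the $r$-th term of $W_N(j,j')$ is the
$\rho$-th term of $\tilde W_p(\iota,\iota')$ multiplied by
$(-1)^{N+p}\kappa^{-1}g(x,y,z)$, where
\[
g(x,y,z)=\frac1{\ds(1+\kappa z)^2}\prod_\pm
\frac{\ds(\frac{1+\kappa}2+\kappa(z\pm x))\,
\ds(\frac{1+\kappa}2+\kappa(z\pm y))}{\ds(1+\kappa(z\pm t))} .
\]
The function $g$ does not depend on the window, and it is exactly
even in $x$ and in $y$. By (\ref{ds}),
\begin{equation}\label{g}
g(x,y,z)=\frac{e^{\kappa G(x,y,z)}}{4\sqrt{s(s-\sigma)}}\bigl(1+O(N^{-1})\bigr).
\end{equation}
Since $j$ and $N$ are integers, the other factors become
\begin{equation}\label{other}
\begin{gathered}
\{2j+1\}=-2\sin2\pi x,\qquad
\lambda_j=i\,(\tilde q/q)^{1/8}\,\tilde\lambda_\iota\,e^{\pi i\kappa x^2},\\
q^{(N^2-1)/4}=(-1)^{pN}(\tilde q/q)^{1/4}\,\tilde q^{\,(p^2-1)/4}\,
e^{\pi i\kappa t^2/2}.
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 3. The sums over $r$.} We use the
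following form of the Poisson formula. Let $R<R'$ be half-integers.
Let $C_\pm$ be the path which goes from $R$ vertically to height
$\pm H$, then horizontally, and then vertically to $R'$. If $\psi$
is holomorphic on the enclosed rectangle and $L\ge0$ is an integer,
the residue theorem gives
\begin{equation}\label{poisson}
\sum_{R<j<R'}\psi(j)=\sum_{|k|\le L}\int_R^{R'}\psi(\zeta)e^{2\pi ik\zeta}d\zeta
+\sum_\pm\int_{C_\pm}\frac{\psi(\zeta)e^{\pm2\pi i(L+1)\zeta}}
{1-e^{\pm2\pi i\zeta}}\,d\zeta .
\end{equation}
For $H\ge1$, the denominators are bounded away from zero.

Apply this to $\psi(\zeta)=g(x,y,\zeta/\kappa-\rho)$ on the window
of $r$, with $L=0$ and $H=\delta_0\kappa_0$. Here
$|x|,|y|\le2\delta$. Write $\zeta=\kappa_0(\rho+z(t_0)+z'+iz'')$. By
(\ref{crit}) and (\ref{g}),
\[
\log|\psi(\zeta)|\le\kappa_0\bigl(V_0-cz'^2+Cz''^2+C\delta^2+C\eta\bigr)+O(1).
\]
On $C_\pm$ we have $|e^{\pm2\pi i\zeta}|=e^{-2\pi\kappa_0|z''|}$,
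and either $|z''|=\delta_0$ or $|z'|=\delta_0+O(N^{-1})$. So these
integrals are $O(e^{\kappa_0(V_0-c)})$. We may also move the
endpoints of the remaining integral slightly, at the same cost.
Therefore
\[
\kappa^{-1}\sum_rg=I(x,y)+O(e^{\kappa_0(V_0-c)}),\qquad
I(x,y)=\int_{z(t)-\delta_0}^{z(t)+\delta_0}g(x,y,z)\,dz .
\]
The function $I$ is holomorphic in $(x,y,t)$, and it is even in $x$
and in $y$. Its phase is a small perturbation of a real phase with a
nondegenerate maximum. So the saddle point method, with (\ref{crit})
and (\ref{g}), gives
\begin{equation}\label{I}
I(x,y)=\kappa^{-1/2}e^{\kappa V(x,y,t)}\Bigl(\frac1{4D^{1/4}}+O(N^{-1})\Bigr)
\end{equation}
uniformly for $|x|,|y|\le2\delta$.

Combining the three steps with Lemma \ref{state}, we obtain, up to a
negligible error,
\begin{equation}\label{mid}
\{N\}J_N=\varepsilon_N\,\tilde q^{\,-f(p^2-1)/4}(\tilde q/q)^{f'/8}
\sum_{\iota}\prod_\alpha\tilde\lambda_{\iota_\alpha}^{b_\alpha}
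\prod_e\tilde W_p(\iota_\alpha,\iota_\beta)\sum_jE(x).
\end{equation}
The inner sum is over the window of $\iota=(\iota_\alpha)$, and
\[
E(x)=e^{-\pi if\kappa t^2/2}\prod_\alpha2\sin(2\pi x_\alpha)\,
e^{\pi i\kappa b_\alpha x_\alpha^2}\prod_{e=\alpha\beta}I(x_\alpha,x_\beta).
\]
The function $E$ is odd in each $x_\alpha$.

\medskip\noindent\emph{Step 4. The sums over $j$.} Regard $j_\alpha$
as a complex variable
$\zeta_\alpha=\kappa_0(\iota_\alpha+\frac12+x'_\alpha+ix''_\alpha)$.
Apply (\ref{poisson}) in each variable, with
$L_\alpha=\lfloor\delta_1|b_\alpha|\rfloor$ and
$H_\alpha=\kappa_0\delta_2/|b_\alpha|$. Since
$\Gamma_\alpha(0,t_0)\ge2\pi$, (\ref{I}) shows that on all the
contours
\begin{equation}\label{bound}
\frac{\log|E|}{\kappa_0}\le(n-1)V_0
-\sum_\alpha\bigl(x_\alpha'^2+2\pi b_\alpha x'_\alpha x''_\alpha\bigr)
+C(B\eta+b_0^{-2})+o(1).
\end{equation}
We add to this the logarithms of the exponential factors in
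(\ref{poisson}), and look at the contribution of each variable. A
variable on the real segment contributes at most $0$. A variable on
$C_\pm$ contributes at most
\[
-x_\alpha'^2+2\pi|b_\alpha x''_\alpha|\,(|x'_\alpha|-\delta_1).
\]
If $|x'_\alpha|\le\delta_1/2$, then $|b_\alpha x''_\alpha|=\delta_2$,
and this is at most $-\pi\delta_1\delta_2$. Otherwise it is at most
$-\delta_1^2/4+2\pi\delta\delta_2\le-\delta_1^2/8$. So every term in
which some variable lies on $C_\pm$ is negligible.

There remain the integrals over the real window, with
$|k_\alpha|\le L_\alpha$. In the variables $x$, this window is a box
within distance $C\eta+O(N^{-1})$ of $[-\delta,\delta]^n$. The
integrand is negligible near the boundary of the box, by
(\ref{bound}). By Stokes' theorem, the integral with index $k$ is
therefore, up to a negligible error,
\[
I_k\prod_\alpha(-1)^{k_\alpha}e^{\pi ik_\alpha(2\iota_\alpha+1)\kappa},\qquad
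I_k=\kappa^n\int_{[-\delta,\delta]^n}E(x)\,
e^{2\pi i\kappa\sum k_\alpha x_\alpha}\,dx .
\]
Since $E$ is odd in each variable, $I_k$ is odd in each $k_\alpha$.
In particular $I_k=0$ if some $k_\alpha=0$. Combining the indices
$\pm k_\alpha$ turns the exponential factor into
$-i\{k_\alpha(2\iota_\alpha+1)\}^{\sim}$. The sum over $\iota$ in
(\ref{mid}) then becomes $\tilde Z_p^{(k)}$, which proves the
expansion.

\medskip\noindent\emph{Step 5. The saddle points.} This step does
not require $\kappa$ to be good. By (\ref{I}), the integrand of
$I_k$ has phase $\kappa\Psi_k$. Translate the box by $i\Im x^k$. On
the region swept out by its boundary, some $|\Re x_\alpha|$ equals
$\delta$. By (\ref{size}), on this region
\[
\kappa_0^{-1}\Re(\kappa\Psi_k)\le(n-1)V_0-\delta^2
+C(\delta\delta_1+B\eta+b_0^{-2}).
\]
At $x^k$, the left side is at least
$(n-1)V_0-C(\delta_1^2+B\eta)$. So the boundary contributes an
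exponentially smaller amount.

On the translated box, the Hessian of $\kappa_0^{-1}\Re(\kappa\Psi_k)$
in the real directions differs from
$-\operatorname{diag}(\Gamma_\alpha(0,t_0))$ by at most
$C(\delta^2+B\eta)$. Indeed, the large terms $2\pi ib_\alpha$ are
imaginary. So this function is strictly concave there, and its
maximum is at the nondegenerate critical point $x^k$. The saddle
point method gives (\ref{Ik}), since
$\kappa^n\kappa^{-(n-1)/2}\kappa^{-n/2}=\kappa^{1/2}$.
\end{proof}

\subsection{}
We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{main}]
The functions $\Phi_\one$ and $A_\one$ are holomorphic on the range
(\ref{range}), and $A_\one$ has no zeros. So (i) follows from
Proposition \ref{geom}.

For (ii), let $t$ first be real. Then $\Re\Phi_0=(n-1)V_0$. By
(\ref{mono}), we have $\Re\Phi_\one>(n-1)V_0-c_0/2$ when $b_0$ is
large, and $\Re\Phi_k<\Re\Phi_\one$ for every other $k$ in
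Proposition \ref{fourier}. For good $\kappa$, the coefficients
$\tilde Z_p^{(k)}$ and the powers of $\tilde q$ are
$O(e^{CB\eta N})$. So if $\eta$ is small enough in terms of $b$, all
the terms with $k\ne\one$ and the error term are
$O(e^{-cN}|e^{NS/\xi}|)$. The constant $c>0$ now depends on $b$.

By Lemma \ref{state}, applied to the color $p$ and the parameter
$-1/\kappa$,
\[
\tilde q^{\,-f(p^2-1)/4}\tilde Z_p=\pm\{p\}^{\sim}J_p(K;\tilde q).
\]
Hence, for a suitable $\varepsilon_N$, the function
\[
\mathcal R_N(t)=e^{-NS/\xi}\Bigl(\{N\}J_N(K;q)
-\varepsilon_N\{p\}^{\sim}J_p(K;\tilde q)\,(\tilde q/q)^{f'/8}I_\one\Bigr)
\]
is $O(e^{-cN})$ whenever $\kappa$ is good. It is holomorphic in $t$,
and the excluded values of $t$ form disjoint sets of diameter
$O(N^{-1})$. By the maximum principle, the bound holds on a whole
neighborhood of $[-1/3,1/3]$.

Next, $\{N\}=\pm2i\sinh(u/2)$ vanishes only at $t=0$, and
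$\{p\}^{\sim}=-2\sin\pi p\kappa$ vanishes there too. So
$\mathcal R_N/\{N\}$ is holomorphic, and it is $O(e^{-cN})$ by the
maximum principle again. Finally,
$\tilde q^{\,f'/8}e^{\kappa\Phi_\one}=e^{NS/\xi}$ by (\ref{defS}),
and $q^{f'/8}=1+O(N^{-1})$. Formula (\ref{asym}) follows from
(\ref{Ik}) and Proposition \ref{geom}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The product $\sin(\pi p\kappa)J_p(K;\tilde q)$ is a nonzero Laurent
polynomial in $\tilde q^{\,1/2}$, because $J_p(K;1)=1$.

For real $a$, we have $\tilde q^{\,1/2}=e^{-\pi iN/a}$ and
$|e^{NS/\xi}|=e^{\kappa\Vol(l,m)/2\pi}$. The polynomial has finitely
many zeros. By the Borel--Cantelli lemma, for almost every $a$ its
absolute value is eventually bounded below by a power of $N$. This
gives the limit in (i). For $p=1$, the polynomial is
$\sin(\pi N/a)$. If $a\ne1$ and this is exponentially small along a
subsequence, then by (\ref{asym}) so is $J_Ne^{-NS/\xi}$. If it is
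not, or if $a=1$, the main term dominates and gives the limit.

If $\pm\Re u>0$, then $|\tilde q|^{\pm1}$ tends to infinity. So the
polynomial is asymptotic to a constant times
$\tilde q^{\,d_\pm}=e^{4\pi^2d_\pm N/\xi}$. We shrink $\mathcal O$
so that this is at least $e^{-cN/2}$ in absolute value, and (ii)
follows.
\end{proof}

\subsection{The other branches of the regulator}
By the quantization theorem of \cite{LW}, the regulator integral is
naturally defined modulo $\pi^2\mathbb{Q}$. Adding such a constant
to $S$ multiplies $e^{NS/\xi}$ by a fractional power of $\tilde q$.
Theorem \ref{main} says that $J_N$ is asymptotically a finite
combination of these determinations, with the coefficients of
$(q^{p/2}-q^{-p/2})J_p(K;q)$.

The modes $k\ne\one$ belong to other branches of the zero locus of
the $A$-polynomial. They are smaller on the unit circle, but their
coefficients grow faster when $q$ leaves it. We take $p=1$, so that
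Corollary \ref{cor} gives the growth rate $\Re((S+2\pi^2)/\xi)$ for
small $u$ with $\Re u>0$.

\begin{theorem}\label{wall}
Let $K=K(T,b)$ have sufficiently large weights. Suppose that a
vertex $\alpha$ of degree $d$ satisfies
$|b_\alpha|\ge2\sqrt d\,|b_\beta|$ for all $\beta\ne\alpha$. Put
$u_0=8\pi d/b_\alpha^2$. There is a holomorphic function $S_2$ on
$|u|<2u_0$ such that, for $u$ near $u_0$ and $\xi=2\pi i+u$,
\[
\lim_{N\to\infty}\frac{\log|J_N(K;e^{\xi/N})|}{N}
=\Re\frac{S_2(u)}\xi>\Re\frac{S(u)+2\pi^2}\xi .
\]
Moreover, $u$ and $2S_2'(u)$ are the complex lengths of the meridian
and the longitude along a family of $PSL_2(\mathbb{C})$
representations of the knot group, which is not the geometric
branch.
\end{theorem}

\begin{proof}
We have $B=|b_\alpha|$. At $u_0$, we have $t=-i\phi$ with
$\phi=4d/B^2$, so (\ref{range}) holds. Also
$\kappa=\kappa_1(1+i\phi)$ with $\kappa_1=N/(1+\phi^2)$, and
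$\kappa$ is good for large $N$. Since
\[
\tilde Z_1^{(k)}=(\{1\}^{\sim})^{1-n}\prod_\beta\{k_\beta\}^{\sim},
\]
the term $\tilde Z_1^{(k)}I_k$ has absolute value
$\exp(\kappa_1Q(k)+o(N))$, where
\[
Q(k)=\Re\bigl((1+i\phi)\Phi_k\bigr)+\pi\phi\Bigl(\sum_\beta k_\beta-n+1\Bigr).
\]
Recall that $\partial\Phi_k/\partial k_\beta=2\pi ix^k_\beta$. The
numbers $B\phi$ and $1/|b_\beta|$ are small, so (\ref{fix}) gives,
for every vertex $\beta$,
\[
\frac{\partial Q}{\partial k_\beta}
=\frac{4\pi d}{B^2}-\frac{2\pi d_\beta k_\beta}{b_\beta^2}(1+\epsilon),
\qquad|\epsilon|\le\frac1{10}.
\]
For $\beta\ne\alpha$ and $k_\beta\ge1$, this is negative by the
hypothesis. For $\beta=\alpha$, it is a positive multiple of
$2-k_\alpha(1+\epsilon)$. The integral of this expression is
positive over $[1,2]$, and negative over $[h,h+1]$ for each integer
$h\ge2$. So $Q$ has a unique maximum on the integer vectors, at
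$k_\alpha=2$ and $k_\beta=1$ for $\beta\ne\alpha$.

For this $k$ we have $A_k\ne0$, and the term dominates the error in
Proposition \ref{fourier}. These strict inequalities persist near
$u_0$. So the limit is as stated, with
\[
S_2=2\pi i\Phi_k+\pi^2f'/2+4\pi^2 .
\]
By (\ref{size}), the points $(x^k(t),t)$ with $|u|<2u_0$ lie in the
deformation space of $M$. By (\ref{NZ}), they satisfy $v=2S_2'$,
$v_\alpha=-4\pi i$, and $v_\beta=-2\pi i$ for $\beta\ne\alpha$. All
the filling curves therefore have trivial holonomy, and we get
representations of the knot group. They have cone angle $4\pi$ along
$C_\alpha$, so they are distinct from the points of the geometric
branch.
\end{proof}

\begin{remark}
For these knots, the neighborhood $\mathcal O$ in Corollary
\ref{cor} cannot contain $u_0$, so it shrinks as the weights grow.
In the direction of the cone angle, the bound $2\pi/3$ comes from
Lemma \ref{max}. Near the angle $\pi$, the sum (\ref{W}) has large
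terms of alternating sign, and we have not treated this range.
\end{remark}

\end{document}
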